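\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\E}{\mathbf{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}

\title{Sparser Sparsification - The Factor $k^k$ in the\\ Sparsification Lemma Is Not Necessary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The sparsification lemma of Impagliazzo, Paturi, and Zane~\cite{ipz} writes a $k$-CNF formula on $n$ variables as a disjunction of $2^{\epsilon n}$ formulas with $c(k,\epsilon)\cdot n$ clauses each. Since the work of Calabro, Impagliazzo, and Paturi~\cite{cip} in 2006, the bound has been $c(k,\epsilon)=(k/\epsilon)^{O(k)}$. We show that the factor $k^{\Theta(k)}$ is not necessary: the lemma holds with $c(k,\epsilon)=((\log k)/\epsilon)^{O(k)}$. The proof runs the random process of satisfying literals from Hertli's analysis of PPSZ~\cite{hertli} and gives each implied clause a \emph{cost}. Few clauses have a small cost, and a large cost is unlikely to last.
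\end{abstract}

\section{Introduction}

A $k$-CNF formula on $n$ variables can have about $n^k$ clauses, while many reductions and algorithms need formulas of linear size. The sparsification lemma bridges this gap. It replaces the formula by an equivalent disjunction of $2^{\epsilon n}$ formulas, each with at most $c(k,\epsilon)\cdot n$ clauses. Impagliazzo, Paturi, and Zane~\cite{ipz} proved it in 1998, with $c(k,\epsilon)$ doubly exponential in $k$. In 2006, Calabro, Impagliazzo, and Paturi~\cite{cip} lowered this to $O(k/\epsilon)^{3k}$. Every later version known to us still has $c(k,\epsilon)=k^{\Theta(k)}$ for fixed $\epsilon$. Koana, Kumabe, and Nederlof~\cite{kkn} give a recent account of the lemma and of its relation to hypergraph containers.

The lemma is a statement about the structure of formulas, and the recent refutation of the Exponential Time Hypothesis~\cite{claude,openai} does not supersede it. Once $k$ grows with $n$, the function $c(k,\epsilon)$ determines how much of the sparse case carries over to general formulas.

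The known proofs branch on sunflowers of clauses. They account for each of the $k$ clause widths separately, which leaves a budget of about $\epsilon/k$ per width and leads to $k^{\Theta(k)}$. A similar factor was removed from the sunflower lemma by Alweiss, Lovett, Wu, and Zhang~\cite{alwz}, and from approximate DNF compression by Lovett and Zhang~\cite{lz} and by Lovett, Wu, and Zhang~\cite{lwz}. These arguments work with random sets from a product distribution. Sparsification has to keep every satisfying assignment, however atypical, and it has remained open whether $k^{\Omega(k)}$ is needed there.

\subsection{Our Contribution}

We prove that it is not needed: the $k$ in the base can be replaced by $\log k$, up to lower-order factors.

\begin{theorem}\label{thm-main}
There are an absolute constant $C$ and a deterministic algorithm with the following property. Let $k\geq 2$, $0<\epsilon\leq 1/2$, and $x:=(\log k)/\epsilon$. Given a $(\leq k)$-CNF formula $F$ on $n\geq1$ variables, the algorithm outputs $r\leq 2^{\epsilon n}$ formulas $F_1,\dots,F_r$ such that
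\begin{enumerate}
\item $F$ is equivalent to $F_1\vee\dots\vee F_r$,
\item every clause of every $F_i$ is a subset of a clause of $F$, and
\item every $F_i$ has at most $(Cx\log^2x)^k\cdot n$ clauses.
\end{enumerate}
It runs in time $2^{\epsilon n}\,2^k\,\poly(n,|F|)$.
\end{theorem}

As $C$ is absolute, $k$ and $\epsilon$ may depend on $n$. The earlier bound gives the following conclusion only for $k=o(\log n/\log\log n)$.

\begin{theorem}\label{thm-growing}
If $k=o(\log n/\log\log\log n)$, then every $(\leq k)$-CNF formula on $n$ variables can be written, in time $2^{o(n)}$, as a disjunction of $2^{o(n)}$ such formulas with $n^{1+o(1)}$ clauses each.
\end{theorem}

Our proof starts from Hertli's analysis of PPSZ for formulas with many satisfying assignments~\cite{hertli}. He builds an assignment by repeatedly choosing a random literal that preserves satisfiability. This process is monotone: supplying a literal that is compatible with an outcome cannot make that outcome less likely. He uses this to analyze a cost function on \emph{frozen} variables, those whose value is implied.

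We stop the same process early and follow implied clauses instead of implied values. As literals are added, a clause of $F$ can be replaced by shorter and shorter implied subclauses. We define a \emph{cost}, which measures how likely it is that such a subclause became implied in the very last step. Monotonicity then gives two complementary facts. There are few subclauses of small cost. And a clause shrinks at most $k$ times, so its cost is unlikely to stay large for long.

Two further ingredients have precedents. Counting a set by planting it into a random object and then decoding it is the method of Razborov~\cite{razborov}, of~\cite{alwz,lwz}, and of Park and Pham~\cite{pp}; Lemma~\ref{lem-persist} adapts it to our process. Testing whether a small set lies in the solution, and forbidding the set otherwise, is familiar from container algorithms, in particular those of Campos and Samotij~\cite{cs}. The cost function and its analysis backwards in time are, to our knowledge, new. Apart from elementary inequalities, the proof uses no outside result.

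Section~\ref{sec-alg} gives the algorithm, reduces its analysis to a combinatorial theorem, and introduces the random process. Section~\ref{sec-cost} defines the cost and proves that theorem.

\subsection{Notation}

A \emph{clause} is a set of literals over distinct variables. A \emph{$(\leq k)$-CNF formula} is a set $F$ of clauses of size at most $k$. We identify an assignment with the set of literals it makes true. For a set $X$ of literals, $\bar X$ is the set of their complements. Thus an assignment $\alpha$ violates a clause $K$ if and only if $\bar K\subseteq\alpha$.

We write $S+y$ for $S\cup\{y\}$ and $S-y$ for $S\setminus\{y\}$. The function $\log$ has base $2$, and $\ln$ has base $e$. All constants hidden by $O(\cdot)$ are absolute, and $O(f)^k$ stands for $(O(f))^k$.

\section{The Sparsification Algorithm}\label{sec-alg}

Let $V$ be a set of $N\geq1$ elements; in the algorithm these are the $2n$ literals. A \emph{complex} is a family $\Delta$ of subsets of $V$ that is closed under taking subsets. For $W\in\Delta$, the family $\Delta^{[W]}:=\{S\subseteq V\mid S\cup W\in\Delta\}$ is again a nonempty complex.

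\begin{definition}
Let $W\in\Delta$. A set $X\subseteq V$ is \emph{excluded by $W$} if $W\cup X\notin\Delta$. It is \emph{critical at $W$} if it is excluded by $W$ and none of its proper subsets is.

Let $\cH$ be a family of sets that are not in $\Delta$. A \emph{$W$-cover} of $\cH$ is a family $\cG$ of sets excluded by $W$ such that every member of $\cH$ contains a member of $\cG$.
\end{definition}

For example, let $\Delta$ consist of all subsets of satisfying assignments of a formula. Then $X$ is excluded by $W$ when $W$ and the formula together imply the clause $\bar X$, and the critical singletons correspond to frozen variables.

We always discard the members of a cover that lie in no member of $\cH$. The following facts are immediate from the definition.

\begin{observation}\label{obs}
\begin{enumerate}
\item[(a)] A set critical at $W$ is nonempty and disjoint from $W$. Every set excluded by $W$ contains a set critical at $W$.
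\item[(b)] Let $W\subseteq W'\subseteq W''\in\Delta$. A set excluded by $W$ is excluded by $W'$. A set critical at both $W$ and $W''$ is critical at $W'$.
\item[(c)] If $\cG$ is a $W$-cover of $\cH$ in $\Delta$, and $\cG'$ is a $W'$-cover of $\cG$ in $\Delta^{[W]}$, then $\cG'$ is a $(W\cup W')$-cover of $\cH$ in $\Delta$.
\end{enumerate}
\end{observation}

The algorithm rests on the next theorem, which we prove in Section~\ref{sec-cost}. The complex in it is arbitrary; in particular, its minimal non-members may be large.

\begin{theorem}\label{thm-cover}
Let $k\geq2$, $0<p\leq1/2$, and $\lambda:=(\log k)/p$. Let $\Delta$ be a nonempty complex, and let $\cH$ be a family of sets of size at most $k$ that are not in $\Delta$. Then there are a set $W\in\Delta$ with $|W|\leq3pN$ and a $W$-cover of $\cH$ of size at most $N\cdot O(\lambda\log\lambda)^k$.
\end{theorem}

\begin{algorithm}[ht]
\caption{\textsc{Sparsify}(formula $F$, real $p$)}
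\begin{algorithmic}
\STATE $V\gets$ the set of all $N=2n$ literals; \ $\cH\gets\{\bar K\mid K\in F\}$; \ $\cW\gets\emptyset$
\WHILE{$\Delta:=\{S\subseteq V\mid S\text{ contains no member of }\cH\cup\cW\}$ is nonempty}
  \FORALL{$W\in\Delta$ with $|W|\leq 3pN$}
    \STATE $\cG_W\gets\emptyset$
    \FORALL{$A\in\cH$, one after the other}
      \IF{$A$ contains no member of $\cG_W$}
        \STATE add to $\cG_W$ all subsets of $A$ that are excluded by $W$
      \ENDIF
    \ENDFOR
  \ENDFOR
  \STATE Among these sets $W$, choose one that minimizes $|\cG_W|$
  \STATE Output the formula $\{\bar X\mid X\in\cG_W\}$ and add $W$ to $\cW$
\ENDWHILE
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The number of sets of at most $3pN$ literals is at most $Q:=(e/3p)^{3pN}$. We run \textsc{Sparsify} with $p=\Theta(\epsilon/\log(1/\epsilon))$, small enough that $Q\leq2^{\epsilon n/3}$. A chosen set $W$ leaves $\Delta$ for good, so there are at most $Q$ iterations. Each tries at most $Q$ sets $W$. Each of these needs at most $2^k|F|+1$ membership tests in $\Delta$, and a test takes time $Q\cdot\poly(n,|F|)$. This gives the running time.

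Every $A\in\cH$ is itself excluded by $W$, so $\cG_W$ is a $W$-cover. Hence every clause of $F$ contains a clause of each output formula, and each output formula implies $F$. Conversely, let $\alpha$ satisfy $F$. Then $\alpha\in\Delta$ at the start and $\Delta=\emptyset$ at the end. Consider the iteration in which $\alpha$ leaves $\Delta$. In it we have $W\subseteq\alpha\in\Delta$, so no subset of $\alpha$ is excluded by $W$. Thus $\alpha$ satisfies the formula output in this iteration. This proves the first statement, and the second holds by construction.

For the third, consider the sets $A$ whose subsets were added to $\cG_W$. No two of them have a common subset excluded by $W$, since the later one would otherwise have been skipped. Every $W$-cover therefore has at least as many members as there are such sets $A$, and $|\cG_W|$ is within a factor $2^k$ of the smallest $W$-cover. By Theorem~\ref{thm-cover}, each output has at most $n\cdot O(\lambda\log\lambda)^k$ clauses. Finally $\lambda=O(x\log(1/\epsilon))=O(x\log x)$, so $\lambda\log\lambda=O(x\log^2x)$.
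\end{proof}

Theorem~\ref{thm-growing} follows with $\epsilon=1/\log\log n$. For large $n$ we then have $x\leq(\log\log n)^2$, so the number of clauses is $n\cdot2^{O(k\log\log\log n)}=n^{1+o(1)}$. Also $|F|\leq n^{O(k)}=2^{o(n)}$.

\medskip
From now on, $k$, $p$, $\Delta$, and $\cH$ are as in Theorem~\ref{thm-cover}. We obtain $W$ from Hertli's process, to which we add idle steps.

\begin{definition}
For a word $u=u_1\cdots u_t$ over $V$, define $W(u)\in\Delta$ as follows. Start with the empty set and read the letters in order. Add the current letter to the set if the result lies in $\Delta$, and \emph{reject} it otherwise.

Let $W_t$ be the set reached after $t$ independent uniform letters, and let $P_t(S):=\Pr[W_t=S]$. For $t\geq1$, $P_t(M)>0$, and $y\in M$, let
\begin{equation}\label{eq-b}
b_t(M,y):=\Pr[W_{t-1}=M-y\mid W_t=M]=\frac{P_{t-1}(M-y)}{N\,P_t(M)} .
\end{equation}
If $P_t(M)=0$, let $b_t(M,y):=0$.
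\end{definition}

The sequence $W_0\subseteq W_1\subseteq\cdots$ is a Markov chain. Started from a set $M\in\Delta$, it is the process of $\Delta^{[M]}$ with $M$ added to every state. The following lemma is our form of the monotonicity property in~\cite{hertli}.

\begin{lemma}\label{lem-insert}
Let $u$ be a word, and let $Y$ be disjoint from $W(u)$ with $W(u)\cup Y\in\Delta$. Then no letter of $u$ lies in $Y$. Insert each element of $Y$ once into $u$, at arbitrary positions. After any prefix of the new word, the process holds the set it holds after the corresponding prefix of $u$, together with the letters inserted so far.

In particular, $b_t(M,y)\leq1/t$. Moreover, if $P_t(S)>0$, $Y\cap S=\emptyset$, and $S\cup Y\in\Delta$, then $P_{t+|Y|}(S\cup Y)>0$.
\end{lemma}

\begin{proof}
Every subset of $W(u)\cup Y$ lies in $\Delta$. A letter of $u$ in $Y$ would therefore not be rejected, contrary to $Y\cap W(u)=\emptyset$. The description of the new run follows by induction on the prefix. An inserted letter, or a letter not rejected in $u$, keeps the set inside $W(u)\cup Y$ and is not rejected. A letter rejected in $u$ is rejected again, because the current set has only grown.

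Now take a word of length $t-1$ that leads to $M-y$, where $M\in\Delta$. It yields $t$ words of length $t$ that lead to $M$, and deleting $y$ recovers it from each of them. Hence $P_t(M)\geq(t/N)P_{t-1}(M-y)$, which gives $b_t(M,y)\leq1/t$. The last statement follows by inserting $Y$ into a word that leads to $S$.
\end{proof}

We next show that few sets stay critical for long. For an integer $\sigma\geq1$ and a set $X$ critical at $M$, let $q_\sigma(M,X)$ be the probability that $X$ is still critical after $\sigma$ steps of the process started from $M$.

\begin{lemma}\label{lem-persist}
\begin{enumerate}
\item[(a)] For $M\in\Delta$ and $a\geq1$, the sum of $q_\sigma(M,X)$ over all sets $X$ of size $a$ that are critical at $M$ is at most $N(N/\sigma)^{a-1}$.
\item[(b)] If $X$ is critical at $S$ and $Y\subsetneq X$, then $X\setminus Y$ is critical at $S\cup Y$, and $q_\sigma(S,X)\leq q_\sigma(S\cup Y,X\setminus Y)$.
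\end{enumerate}
\end{lemma}

\begin{proof}
(a) By passing to $\Delta^{[M]}$ we may assume $M=\emptyset$. We count pairs $(u,X)$, where $u$ has length $\sigma$, $|X|=a$, $X\notin\Delta$, and $X$ is critical at $W(u)$. Choose $v\in X$ and insert the elements of $X-v$ into $u$. By Lemma~\ref{lem-insert}, this gives at least $\sigma^{a-1}$ different words $u'$, all with $W(u')+v=W(u)\cup X$.

Let $X'\notin\Delta$ be any subset of $W(u')+v$ of size at most $a$. Then $X'\cap X$ is excluded by $W(u)$, so $X\subseteq X'$ by criticality, and hence $X'=X$. Thus $(u',v)$ determines $X$. It also determines $u$, by deleting the letters of $X-v$. The number of pairs is therefore at most $N^{\sigma+a-1}\cdot N/\sigma^{a-1}$. Dividing by $N^\sigma$ gives the bound.

(b) The first claim follows from the definition. Suppose that a word leads from $S$ to a set $S'$ at which $X$ is critical. Then $Y\cap S'=\emptyset$ and $S'\cup Y\in\Delta$. Apply Lemma~\ref{lem-insert} in $\Delta^{[S]}$, inserting $Y$ at the front. It shows that the same word leads from $S\cup Y$ to $S'\cup Y$, where $X\setminus Y$ is critical.
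\end{proof}

Part (a) already gives a bound of the known order, which we use as a starting point.

\begin{lemma}\label{lem-weak}
If $N\geq12k/p$, there are a set $W\in\Delta$ with $|W|\leq pN$ and a $W$-cover of $\cH$ of size at most $N(4k/p)^k$.
\end{lemma}

\begin{proof}
Let $\sigma:=\lfloor pN/k\rfloor$, so that $1\leq N/\sigma\leq2k/p$, and let $W:=W_{k\sigma}$. Let $\cG$ consist of the sets of size at most $k$ that are critical at both $W_{i\sigma}$ and $W_{(i+1)\sigma}$ for some $0\leq i<k$.

For $A\in\cH$, Observation~\ref{obs} gives a chain $A\supseteq X_0\supseteq\dots\supseteq X_k$ with $X_i$ critical at $W_{i\sigma}$. These $k+1$ sets have sizes between $1$ and $k$, so two consecutive ones are equal. Hence $\cG$ is a $W$-cover. By Lemma~\ref{lem-persist}(a), $\E|\cG|\leq k^2N(2k/p)^{k-1}\leq N(4k/p)^k$.
\end{proof}

\section{Analysis using the Cost of a Critical Set}\label{sec-cost}

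The factor $k^k$ arises in Lemma~\ref{lem-weak} because all of $X-v$ is inserted into one window of length $pN/k$. We will insert only about $k/\log k$ elements into such a window and let the others use the whole run. The difficulty is to identify these other elements afterwards, and the cost measures this difficulty. The result is the following.

\begin{theorem}\label{thm-step}
Let $N\geq12k/p$, and suppose $|\cH|\leq ND^k$ with $D\geq2$. Then there are a set $W\in\Delta$ with $|W|\leq pN$ and a $W$-cover of $\cH$ of size at most $N\cdot O(\lambda\log D)^k$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm-cover}]
If $N<12k/p$, take $W=\emptyset$ and the cover $\cH$. With $\gamma:=p/12$ we have
\[|\cH|\leq\sum_{i\leq k}\binom Ni\leq\gamma^{-k}(1+\gamma)^N\leq(12e/p)^k,\]
which suffices.

Otherwise, apply Lemma~\ref{lem-weak} and then Theorem~\ref{thm-step} twice. Each time, pass to $\Delta^{[W]}$ and replace $\cH$ by the cover just found. By Observation~\ref{obs}(c), the result is a cover for a set of size at most $3pN$. The three covers have sizes at most $ND_0^k$, $ND_1^k$, and $ND_2^k$, where
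\[D_0=4k/p,\qquad D_1=O(\lambda\log D_0)=O(\lambda^2),\qquad D_2=O(\lambda\log D_1)=O(\lambda\log\lambda).\qedhere\]
\end{proof}

It remains to prove Theorem~\ref{thm-step}. We fix the parameters
\[B:=\lceil\log k\rceil,\qquad z:=\lfloor k/B\rfloor,\qquad R:=4z+2,\]
\[\sigma:=\lfloor pN/(2BR)\rfloor,\qquad\tau:=BR\sigma,\qquad m:=4Bk\ln(672D).\]
They satisfy
\begin{equation}\label{eq-par}
k^z\leq2^k,\qquad BR\leq6k,\qquad\sigma\geq1,\qquad3k\leq pN/4\leq\tau\leq pN/2,\qquad m\geq k.
\end{equation}
We run the process for $2\tau$ steps. The second half of the run consists of $B$ \emph{blocks}, each made of $R$ \emph{rounds} of $\sigma$ steps.

\begin{definition}
Let $P_t(S)>0$, let $X$ be critical at $S$, and let $Y\subsetneq X$. An element $y\in S$ is \emph{pivotal} if $(S\cup X)-y\in\Delta$. For $Z\subseteq Y$, let
\[h_t(S,X,Z):=\sum_{y\in S\text{ pivotal}}b_{t+|Z|}(S\cup Z,\,y).\]
The \emph{cost} $c_t(S,X,Y)$ is the expectation of $h_t(S,X,Z)$, where we choose $i\in\{1,\dots,|Y|\}$ uniformly and then a subset $Z\subseteq Y$ of size $i$ uniformly. If $Y=\emptyset$, the cost is $0$.

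Let $\tau<t\leq2\tau-\sigma$. A set $X$ with $|X|\leq k$ is \emph{cheap at time $t$} if it is critical at both $W_t$ and $W_{t+\sigma}$, and there is a set $Y\subsetneq X$ with $|X\setminus Y|\leq z+1$ and $c_t(W_t,X,Y)\leq m/\tau$.
\end{definition}

Thus $h_t(S,X,Z)$ is the probability that the last step added a pivotal element, given that the process has reached $S\cup Z$ after $t+|Z|$ steps. We need two lemmas about cheap sets.

\begin{lemma}\label{lem-few}
For each $t$ with $\tau<t\leq2\tau-\sigma$, the expected number of sets that are cheap at time $t$ is at most $N\cdot O(m/(kp))^k$.
\end{lemma}

\begin{lemma}\label{lem-often}
Let $A\in\cH$. With probability at least $1-D^{-k}$, some subset of $A$ is cheap at $\sigma/2$ or more different times.
\end{lemma}

We postpone their proofs and first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm-step}]
Let $W:=W_{2\tau}$, so $|W|\leq pN$. Let $\cG_1$ consist of the sets that are cheap at $\sigma/2$ or more times. Let $\cG_2$ consist of the members of $\cH$ that contain no member of $\cG_1$. Then $\cG_1\cup\cG_2$ is a $W$-cover of $\cH$.

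By Lemma~\ref{lem-often}, $\E|\cG_2|\leq|\cH|D^{-k}\leq N$. Summing Lemma~\ref{lem-few} over the at most $\tau$ times gives
\[\E|\cG_1|\leq\frac{2\tau}{\sigma}\,N\cdot O\Big(\frac m{kp}\Big)^k=N\cdot O(\lambda\log D)^k,\]
since $2\tau/\sigma=2BR\leq12k$ and $m/k=O(\log k\log D)$. Some outcome of the process therefore gives a cover of the required size.
\end{proof}

\subsection{Remaining Proofs}

For the first lemma, we move $Y$ from $X$ into the state of the process. A small cost ensures that the enlarged state does not arise in too many ways.

\begin{proof}[Proof of Lemma~\ref{lem-few}]
Fix integers $j\geq0$ and $1\leq a\leq z+1$ with $j+a\leq k$. There are at most $k^2$ such pairs. Call a triple $(S,X,Y)$ \emph{admissible} if $P_t(S)>0$, $X$ is critical at $S$, $Y\subseteq X$, $|Y|=j$, $|X\setminus Y|=a$, and $c_t(S,X,Y)\leq m/\tau$. The expected number of cheap sets that are witnessed by these sizes is at most
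\[\Sigma:=\sum_{(S,X,Y)\text{ admissible}}P_t(S)\,q_\sigma(S,X).\]
Write $M:=S\cup Y$ and $U:=X\setminus Y$. The triple is determined by $(M,U,Y)$. By Lemma~\ref{lem-persist}(b), $U$ is critical at $M$ and $q_\sigma(S,X)\leq q_\sigma(M,U)$. We claim that for fixed $M$ and $U$,
\begin{equation}\label{eq-claim}
\sum_{Y}P_t(M\setminus Y)\leq\frac1{j!}\Big(\frac{N(m+k)}{\tau}\Big)^jP_{t+j}(M),
\end{equation}
where $Y$ ranges over the sets that give an admissible triple.

This is clear for $j=0$, so let $j\geq1$. Define
\[\Pi:=\{y\in M\mid(M\cup U)-y\in\Delta\},\]
which does not depend on $Y$. For a sequence $y_1,\dots,y_j$ of distinct elements of $\Pi$, let $M_i:=M\setminus\{y_1,\dots,y_i\}$ and
\[\beta_i:=b_{t+j-i+1}(M_{i-1},y_i),\qquad H_i:=\sum_{y\in\Pi\cap M_{i-1}}b_{t+j-i+1}(M_{i-1},y).\]
The number $H_i$ depends only on $y_1,\dots,y_{i-1}$, and it is the sum of $\beta_i$ over all choices of $y_i$. Summing first over $y_j$, then over $y_{j-1}$, and so on, we get
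\begin{equation}\label{eq-kraft}
\sum_{y_1,\dots,y_j}\ \prod_{i=1}^j\frac{\beta_i}{H_i}\leq1,
\end{equation}
where the sum is over the sequences in which all $\beta_i$ are positive.

Now take an admissible triple for $M$ and $U$. Since $M\cup U=S\cup X$ and $X$ is critical at $S$, we have $Y\subseteq\Pi$. Also $\Pi\cap S$ is exactly the set of pivotal elements. Let $y_1,\dots,y_j$ be any ordering of $Y$. All $\beta_i$ are positive by Lemma~\ref{lem-insert}, and by~\eqref{eq-b} their product telescopes:
\[\prod_{i=1}^j\beta_i=\frac{P_t(M\setminus Y)}{N^jP_{t+j}(M)}.\]
With $Z_i:=\{y_i,\dots,y_j\}$ we have $M_{i-1}=S\cup Z_i$ and $t+j-i+1=t+|Z_i|$. By Lemma~\ref{lem-insert}, each element of $Z_i$ contributes at most $1/\tau$ to $H_i$. Hence $H_i\leq h_t(S,X,Z_i)+k/\tau$.

If the ordering is uniformly random, then $Z_i$ is a uniformly random subset of $Y$ of size $j-i+1$. So the mean $\bar H:=\frac1j\sum_iH_i$ has expectation at most $c_t(S,X,Y)+k/\tau\leq(m+k)/\tau$. The inequality of arithmetic and geometric means and Jensen's inequality give
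\[\E\Big[\prod_{i=1}^j\frac1{H_i}\Big]\geq\E\big[\bar H^{-j}\big]\geq\Big(\frac\tau{m+k}\Big)^j .\]
The $j!$ orderings of $Y$ therefore contribute at least
\[j!\,\Big(\frac\tau{m+k}\Big)^j\,\frac{P_t(M\setminus Y)}{N^jP_{t+j}(M)}\]
to~\eqref{eq-kraft}. Summing over $Y$ proves~\eqref{eq-claim}.

Multiply~\eqref{eq-claim} by $q_\sigma(M,U)$. Sum over $U$ using Lemma~\ref{lem-persist}(a), and then over $M$. This gives
\[\Sigma\leq N\Big(\frac N\sigma\Big)^{a-1}\Big(\frac N\tau\Big)^j\frac{(m+k)^j}{j!}
=N\,(BR)^{a-1}\Big(\frac N\tau\Big)^{a-1+j}\frac{(m+k)^j}{j!}.\]
By~\eqref{eq-par}, we have $(BR)^{a-1}\leq(6k)^z\leq12^k$ and $1\leq N/\tau\leq4/p$. Moreover,
\[\frac{(m+k)^j}{j!}\leq\frac{(m+k)^k}{k!}\leq\Big(\frac{2em}{k}\Big)^k.\]
Hence $\Sigma\leq N\cdot O(m/(kp))^k$, and the sum over $j$ and $a$ has the same form.
\end{proof}

For the second lemma, we run time backwards. While $X$ stays excluded, no step adds a pivotal element. If the cost is large, this is unlikely to go on for long.

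\begin{proof}[Proof of Lemma~\ref{lem-often}]
A \emph{pattern} consists of a block, whose rounds have the boundaries $t_0<t_1<\dots<t_R$, and a chain
\[A\supseteq X_0\supseteq X_1\supseteq\dots\supseteq X_R\neq\emptyset\qquad\text{with }|X_0\setminus X_R|\leq z.\]
The pattern \emph{occurs} if $X_i$ is critical at $W_{t_i}$ for every $i$.

Some pattern always occurs. Indeed, Observation~\ref{obs} gives a decreasing chain of subsets of $A$ that are critical at the successive round boundaries of all blocks. This chain loses fewer than $k$ elements in total, so it loses at most $z$ in one of the $B$ blocks.

A pattern is described by its block, the set $X_R$, and at most $z$ pairs of an element and the round in which it is lost. By~\eqref{eq-par}, the number of patterns is at most
\begin{equation}\label{eq-patterns}
B\cdot2^k\,(kR+1)^z\leq4^k(7k^2)^z\leq112^k .
\end{equation}

Fix a pattern, and let $Y$ be $X_R$ with one fixed element removed. Call an index $i\leq R-2$ \emph{quiet} if $X_i=X_{i+1}=X_{i+2}$. The chain changes at most $z$ times, so at least $R-1-2z=R/2$ indices are quiet. Let $\cT$ be the set of times $t$ with $t_i<t\leq t_{i+1}$ for a quiet $i$, and put $X(t):=X_i$ for such $t$. Then $|\cT|\geq R\sigma/2$.

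Suppose that the pattern occurs. For $t\in\cT$, the set $X(t)$ is critical at $W_{t-1}$, $W_t$, and $W_{t+\sigma}$, by Observation~\ref{obs}(b). Also $Y\subsetneq X(t)$ and $|X(t)\setminus Y|\leq z+1$. We say that the pattern \emph{fails} if it occurs and $c_t(W_t,X(t),Y)>m/\tau$ for at least half of the times $t\in\cT$.

If the pattern occurs and does not fail, then $X(t)$ is cheap at time $t$ for at least $R\sigma/4$ values of $t$. Since $X(t)$ takes at most $z+1$ values, one subset of $A$ is cheap at least $R\sigma/(4z+4)\geq\sigma/2$ times. By~\eqref{eq-patterns}, it therefore suffices to show that
\begin{equation}\label{eq-fail}
\Pr[\text{the pattern fails}]\leq6^k\,e^{-m/(4B)}=(112D)^{-k}.
\end{equation}

If the pattern fails, then its costs at the times in $\cT$ sum to at least $\frac{R\sigma}4\cdot\frac m\tau=\frac m{4B}$. The distribution of $Z$ in the definition of the cost depends only on $Y$, and not on $t$. Hence a single set $Z\subseteq Y$ satisfies
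\begin{equation}\label{eq-heavy}
\sum_{t\in\cT}h_t(W_t,X(t),Z)\geq\frac m{4B}.
\end{equation}
Fix one of the at most $2^k$ sets $Z\subseteq Y$, and let $d:=|Z|$. Let $\mathcal E$ be the set of words of length $t_R$ for which the pattern occurs and~\eqref{eq-heavy} holds. We show that $\Pr[\mathcal E]\leq3^ke^{-m/(4B)}$, which implies~\eqref{eq-fail}.

Consider a uniformly random word of length $t_R+d$, with states $W'_0,\dots,W'_{t_R+d}$. For $t\in\cT$, call an element $y\in W'_{t+d}\setminus Z$ \emph{marked at $t$} if $(W'_{t+d}\cup X(t))-y\in\Delta$. Define
\[\eta_t:=\sum_{y\text{ marked at }t}b_{t+d}(W'_{t+d},y),\]
which is a function of $W'_{t+d}$. Let $I_t$ be $0$ if $W'_{t+d-1}=W'_{t+d}-y$ for an element $y$ marked at $t$, and let $I_t$ be $1$ otherwise. By the Markov property and~\eqref{eq-b},
\[\E\big[I_te^{\eta_t}\mid W'_{t+d},\dots,W'_{t_R+d}\big]=(1-\eta_t)e^{\eta_t}\leq1 .\]
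For $t'>t$, the factor $I_{t'}e^{\eta_{t'}}$ is determined by the states in this condition. Removing the factors one by one, the earliest first, we obtain
\[\E\Big[\prod_{t\in\cT}I_te^{\eta_t}\;\Big|\;W'_{t_R+d}\Big]\leq1 .\]
Let $\mathcal E'$ be the event that $Z\subseteq W'_{t_R+d}$, that $I_t=1$ for all $t\in\cT$, and that $\sum_{t\in\cT}\eta_t\geq m/(4B)$. The first condition requires every element of $Z$ to appear among the $t_R+d\leq3\tau$ letters. Markov's inequality, applied conditionally on $W'_{t_R+d}$, now gives
\begin{equation}\label{eq-upper}
\Pr[\mathcal E']\leq(3\tau/N)^d\,e^{-m/(4B)} .
\end{equation}

Finally, take a word $u\in\mathcal E$. Since $X_R$ is critical at $W(u)$ and $Z\subsetneq X_R$, Lemma~\ref{lem-insert} applies to $Z$. Insert the elements of $Z$ among the first $\tau$ letters of $u$. This gives at least $\tau^d$ different words, and deleting the letters of $Z$ recovers $u$ from each of them.

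For each new word, $W'_{t+d}=W_t\cup Z$ whenever $\tau\leq t\leq t_R$. For $t\in\cT$, the elements marked at $t$ are thus exactly the pivotal elements for $W_t$ and $X(t)$, and so $\eta_t=h_t(W_t,X(t),Z)$. If $I_t$ were $0$, we would have $W_{t-1}=W_t-y$ for a pivotal $y$. As $y\notin X(t)$, this would give
\[W_{t-1}\cup X(t)=(W_t\cup X(t))-y\in\Delta,\]
although $X(t)$ is excluded by $W_{t-1}$. Hence all the new words lie in $\mathcal E'$, and
\[\Pr[\mathcal E']\geq(\tau/N)^d\,\Pr[\mathcal E].\]
Together with~\eqref{eq-upper}, this yields $\Pr[\mathcal E]\leq3^de^{-m/(4B)}\leq3^ke^{-m/(4B)}$.
\end{proof}

\section{Conclusion}

The sparsification lemma holds with $((\log k)/\epsilon)^{O(k)}$ clauses per variable. For fixed $\epsilon$, this lowers the density from $2^{O(k\log k)}$ to $2^{O(k\log\log k)}$. The argument never uses that the elements of $V$ are literals, so it sparsifies independent sets and hitting sets of hypergraphs in the same way.

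We have not been able to remove the remaining $\log k$. It enters through the number $B$ of blocks, for two reasons. Each of the $z$ elements inserted into a single round contributes a factor $O(k)$ in Lemma~\ref{lem-few}. The order in which these elements are lost contributes a factor $k^{O(z)}$ in~\eqref{eq-patterns}. Whether $(1/\epsilon)^{O(k)}$ clauses per variable suffice remains open. Such a bound would extend Theorem~\ref{thm-growing} to all $k=o(\log n)$.

Our algorithm lacks two properties that are available with the old density. It stores the family $\cW$, so it may use space $2^{\Theta(\epsilon n)}$, while the algorithm of~\cite{ipz} can be run in polynomial space. Also, its formulas may share satisfying assignments, so it does not give the counting version of Dell et al.~\cite{dell}. We leave open whether either property can be combined with the new bound.

\begin{thebibliography}{99}

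\bibitem{alwz} R. Alweiss, S. Lovett, K. Wu, and J. Zhang. Improved bounds for the sunflower lemma. \emph{Annals of Mathematics}, 194(3), 2021.

\bibitem{cip} C. Calabro, R. Impagliazzo, and R. Paturi. A duality between clause width and clause density for SAT. In \emph{Proc.\ CCC}, 2006.

\bibitem{cs} M. Campos and W. Samotij. Towards an optimal hypergraph container lemma. arXiv preprint, 2024.

\bibitem{claude} Claude (Anthropic). Preprint on a subexponential-time algorithm for 3-SAT, 2026. Cited after~\cite{kkn}.

\bibitem{dell} H. Dell, T. Husfeldt, D. Marx, N. Taslaman, and M. Wahl\'en. Exponential time complexity of the permanent and the Tutte polynomial. \emph{ACM Transactions on Algorithms}, 10(4), 2014.

\bibitem{hertli} T. Hertli. 3-SAT faster and simpler - Unique-SAT bounds for PPSZ hold in general. In \emph{Proc.\ FOCS}, 2011.

\bibitem{ipz} R. Impagliazzo, R. Paturi, and F. Zane. Which problems have strongly exponential complexity? \emph{Journal of Computer and System Sciences}, 63(4), 2001. Preliminary version in \emph{Proc.\ FOCS}, 1998.

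\bibitem{kkn} T. Koana, S. Kumabe, and J. Nederlof. Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers. arXiv:2612.05927, 2026.

\bibitem{lwz} S. Lovett, K. Wu, and J. Zhang. Decision list compression by mild random restrictions. \emph{Journal of the ACM}, 68(6), 2021.

\bibitem{lz} S. Lovett and J. Zhang. DNF sparsification beyond sunflowers. In \emph{Proc.\ STOC}, 2019.

\bibitem{openai} OpenAI. The Exponential Time Hypothesis is false. Preprint, 2026.

\bibitem{pp} J. Park and H. T. Pham. A proof of the Kahn--Kalai conjecture. \emph{Journal of the American Mathematical Society}, 37(1), 2024.

\bibitem{razborov} A. A. Razborov. Bounded arithmetic and lower bounds in Boolean complexity. In \emph{Feasible Mathematics II}, Birkh\"auser, 1995.

\end{thebibliography}

\end{document}
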